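\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Control}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\oR}{\overline{R}}
\newcommand{\oP}{\overline{P}}
\newcommand{\ou}{\overline{u}}
\newcommand{\hd}{\hat\delta}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Conservation laws in isotropic random environments]{On the Stochastic Homogenization of Viscous Conservation Laws in Isotropic Random Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
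Viscous scalar conservation laws in dimension at least three are shown to homogenize in the diffusive scaling when the flux is a small, time-independent, statistically isotropic random field of finite range. No gradient or divergence-free structure is assumed. The limit is almost surely a deterministic nonlinear diffusion equation. For the elliptic problem the convergence has an algebraic rate, uniformly in the data, and the steady states are classified. This is a nonlinear counterpart of the theorems of Bricmont and Kupiainen and of Sznitman and Zeitouni. The proof does not use those theorems. It is a self-contained renormalization of the nonlinear resolvent.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines, for $d\geq3$, the large-scale behavior of a density $u\in[0,1]$ governed by
\begin{equation}\label{eq}
u_t=\Delta u-\Div F(x,u,\omega)\quad\text{on }\R^d\times(0,\infty),
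\end{equation}
where the flux $F:\R^d\times[0,1]\times\Omega\to\R^d$ is a measurable random field on a probability space $(\Omega,\mathbb P)$. The model case is $F=b(x,\omega)u(1-u)$, the mean-field equation for particles with exclusion in a random drift $b$.

The environment is stationary and isotropic. For every $y\in\R^d$ and every signed permutation matrix $r$,
\begin{equation}\label{sym}
\text{the field }(x,u)\mapsto r^{-1}F(rx+y,u)\text{ has the same law as }F.
\end{equation}
It has a finite range of dependence. Whenever $\dist(U,V)\geq1$,
\begin{equation}\label{dep}
\text{the restrictions of }F\text{ to }U\times[0,1]\text{ and }V\times[0,1]\text{ are independent.}
\end{equation}
Lastly, it is small. For an integer $N=N(d)$ and a constant $\eta=\eta(d)>0$ fixed in Section~\ref{s:ind}, the flux is $C^{N+1}$ in $u$, with
\begin{equation}\label{small}
F(x,0)=F(x,1)=0\quad\text{and}\quad|\partial_u^kF|\leq\eta\ \text{ for }0\leq k\leq N+1.
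\end{equation}

The diffusive rescaling of \eqref{eq} has a singular flux:
\begin{equation}\label{par}
u^\epsilon_t=\Delta u^\epsilon-\tfrac1\epsilon\Div F(\tfrac x\epsilon,u^\epsilon,\omega),\qquad u^\epsilon(\cdot,0)=u_0.
\end{equation}
The main result is that its solutions obey Fick's law with a density-dependent diffusivity.

\begin{thm}\label{t:par}
Assume $d\geq3$ and \eqref{sym}--\eqref{small}. There are a deterministic $\Phi\in C^3([0,1])$ with $\frac12\leq\Phi'\leq2$, stationary random fields $m(\cdot,\rho)$ for $\rho\in[0,1]$, and an event of full probability on which the following holds. For every integrable $u_0:\R^d\to[0,1]$, let $\ou$ solve
\[
\ou_t=\Delta\Phi(\ou),\qquad\ou(\cdot,0)=u_0.
\]
Then, for every $t>0$, as $\epsilon\to0$,
\[
u^\epsilon(\cdot,t)\rightharpoonup\ou(\cdot,t)\ \text{weakly-$*$ in }L^\infty\quad\text{and}\quad u^\epsilon(\cdot,t)-m\big(\tfrac\cdot\epsilon,\ou(\cdot,t)\big)\to0\ \text{in }L^1_{\rm loc}.
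\]
\end{thm}

Theorem~\ref{t:par} is deduced from a quantitative statement for the bounded solutions of
\begin{equation}\label{ell}
u^\epsilon-\Delta u^\epsilon+\tfrac1\epsilon\Div F(\tfrac x\epsilon,u^\epsilon,\omega)=f\quad\text{and}\quad\ou-\Delta\Phi(\ou)=f\quad\text{on }\R^d.
\end{equation}
No regularity is required of $f$, which may depend on $\epsilon$ and $\omega$.

\begin{thm}\label{t:ell}
Under the same assumptions there is $c=c(d)>0$ such that, almost surely, for all $\epsilon<\epsilon_0(\omega)$, all measurable $f:\R^d\to[0,1]$, all $|x|\leq\epsilon^{-1/2}$ and all Lipschitz $\phi$ supported in $B_1(x)$, the solutions of \eqref{ell} satisfy
\[
\big|u^\epsilon(x)-m\big(\tfrac x\epsilon,\ou(x)\big)\big|\leq\epsilon^c\quad\text{and}\quad\Big|\int\phi\,(u^\epsilon-\ou)\Big|\leq\epsilon^c\norm{\nabla\phi}_\infty.
\]
\end{thm}

The fields $m$ take the place of the invariant density of the linear theory. They are characterized by a Liouville theorem.

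\begin{thm}\label{t:lio}
Under the same assumptions $\E\,m(0,\rho)=\rho$. Almost surely, $m$ is continuous, it is nondecreasing in $\rho$, and the solutions $u:\R^d\to[0,1]$ of $\Delta u=\Div F(x,u,\omega)$ are exactly the functions $m(\cdot,\rho)$.
\end{thm}

The linearization of \eqref{eq} about a solution $u$ is the forward equation of the diffusion with drift $\partial_uF(x,u(x),\omega)$. At $u=0$ this is an isotropic diffusion of the type studied by Sznitman and Zeitouni \cite{SZ}. At other solutions their theory does not apply, since the drift then depends on the whole environment and on the data. It has no finite range of dependence, and in general it is neither stationary nor isotropic.

There is a second difficulty. On scale $\ell$, the flux through a box depends on the density in that box, which is influenced by all the other boxes. To recover independence, the flux must be shown to vary slowly with the density. Crude estimates lose a power of $\ell$ for each derivative, and traps of the linearized diffusion make the response to a change of density large.

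The proof is an induction on scales for the resolvent $R_\ell$ of \eqref{eq} with time step $\ell^2$. Three statements are propagated, each uniformly in the data.
\begin{enumerate}
\item Every linearized diffusion obeys Brownian bounds on its Green function, up to a factor $\ell^\tau$ with $\tau$ small.
\item The first $N$ derivatives of $R_\ell$ cost only a small power $\ell^\zeta$ each.
\item In a weak norm, $R_\ell$ is within $\ell^{-1/100}$ of the resolvent of a nonlinear diffusion equation.
\end{enumerate}
By interpolation, (2) and (3) show that the derivatives of $R_\ell$ homogenize as well. This yields (1) and (2) on the next scale. It also decouples the boxes, so that a cancellation due to isotropy yields (3). In this way no cancellation has to be found in the linearized environments themselves.

The linear theory begins with Bricmont and Kupiainen \cite{BK} for random walks and with \cite{SZ} for diffusions. Exit laws were treated by Bolthausen and Zeitouni \cite{BZ}. Building on \cite{SZ}, Fehrman obtained an invariant measure \cite{F1}, a Liouville property \cite{F2}, the convergence of exit laws \cite{F3}, and the homogenization of exit times and linear Dirichlet problems with an algebraic rate \cite{F4}. The last paper is the starting point of this one.

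The closest nonlinear work is that of Bricmont and Kupiainen \cite{BK2}. They pose the problem of deriving a nonlinear diffusion equation from a conservative dynamics. They prove diffusion when the randomness mixes exponentially in time and the data are small in $L^1$, and in that regime the limit is linear. For periodic fluxes, steady states, homogenization and long-time behavior were studied by Dalibard \cite{D1,D2}; see also \cite{RCM}. Nonlinear diffusive limits in random media are known for monotone operators in divergence form \cite{CDS}, for porous medium equations \cite{P}, and for reversible lattice gases \cite{Q}. No earlier result appears to cover a static, nonreversible random flux at densities of order one.

Several ideas are borrowed. The superexponential scales and the running effective coefficient follow \cite{SZ}. The use of transience against rare bad regions is found in \cite{BZ,SZ}. Interpolating between a small low norm and a large high norm, and smoothing to avoid a loss of derivatives, is the device of Nash and Moser \cite{M}. That homogenization commutes with linearization was shown for convex variational problems in \cite{AFK}. The passage from resolvents to semigroups follows \cite{BP,CL}. As in \cite{SZ}, the results are perturbative, and the exponents are far from optimal.

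Section~\ref{s:pre} collects deterministic facts and Section~\ref{s:ind} sets up the induction. Statements (1), (2) and (3) are propagated in Sections~\ref{s:lin}, \ref{s:smo} and~\ref{s:err}. Theorems~\ref{t:ell} and~\ref{t:lio} are proven in Section~\ref{s:hom}, and Theorem~\ref{t:par} in Section~\ref{s:par}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}
The ball of radius $r$ about $x$ is $B_r(x)$. The spatial gradient is $\nabla$, and $D$ is the Fr\'echet derivative of a map on $L^\infty(\R^d)$. The weak norm on scale $s$ is
\[
[w]_{s,x}=\sup\Big\{s^{-d}\int\phi w\ :\ \phi\text{ supported in }B_s(x),\ s|\nabla\phi|\leq1\Big\}.
\]
Lipschitz test functions with larger support are handled by a partition of unity. The operator $\cG_s=(1-s^2\Delta)^{-1}$ has a kernel of mass one, and $\cG_s(x)\leq Cs^{-2}|x|^{2-d}e^{-3|x|/4s}$. Constants never depend on $\omega$, $\eta$ or the scale.

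\subsection{The Random Environment}
Let $\mathcal F$ be the set of Borel maps $\R^d\times\R\to\R^d$ which are $C^{N+1}$ in $u$, vanish for $u=0$ and $|u|\geq2$, and satisfy $|\partial_u^kF|\leq\eta\leq1$ for $k\leq N+1$. This set is convex and is preserved by multiplication by indicator functions of $x$. Extend the flux in $u$ by a fixed linear extension operator, and adjust $\eta$ by a constant factor. The standing assumption is then
\begin{equation}\label{steady}
d\geq3,\quad F(\cdot,\cdot,\omega)\in\mathcal F\text{ for all }\omega,\quad\eqref{sym}\text{ and }\eqref{dep}.
\end{equation}

\subsection{Existence, Uniqueness and Crude Bounds}
For a measurable drift $|\beta|\leq1$, let $Y$ be the diffusion with generator $\Delta+\beta\cdot\nabla$. Its law and expectation are written $\mathbf P_x$ and $\mathbf E_x$. Let $G_s(x,y)$ be the Green function of $Y$ started at $x$ and killed at an independent exponential time $\mathsf e_s$ of mean $s^2$. For $s\geq1$,
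\begin{equation}\label{crude}
G_s(x,y)\leq C(|x-y|^{2-d}+s^2)e^{-c|x-y|/s^2}\quad\text{and}\quad|\nabla_xG_s(x,y)|\leq\frac{CG_s(x,y)}{1\wedge|x-y|}.
\end{equation}
The first bound follows from the Gaussian bounds for times $t\leq1$ and from $\mathbf E_xe^{c|Y_t-x|/s^2}\leq Ce^{t/2s^2}$. The second follows from the interior gradient estimate and Harnack's inequality. For bounded $w_0$ and $H$, the unique bounded solution of $w-s^2(\Delta w-\Div(\beta w))=w_0+s^2\Div H$ is
\begin{equation}\label{rep}
w(y)=\int\big(s^{-2}G_s(x,y)w_0(x)-\nabla_xG_s(x,y)\cdot H(x)\big)\,dx.
\end{equation}

For $F\in\mathcal F$ and bounded $f$, let $u=R_sf$ be the bounded solution of
\[
u-s^2(\Delta u-\Div F(x,u))=f.
\]
The map $u\mapsto u+s^2\cG_s\Div F(\cdot,u)$ is $C^N$ on $L^\infty$, and by \eqref{rep} its derivative has a uniformly bounded inverse. By Hadamard's theorem it is a diffeomorphism, so $R_s$ is well defined and $C^N$. Differentiating the equation and using \eqref{crude} bounds the derivatives of $R_s$ by $Cs^C$ for $s\geq1$. The first derivative is
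\[
DR_s(f)w(y)=s^{-2}\int G_s(x,y)w(x)\,dx\quad\text{with}\quad\beta(x)=\partial_uF(x,R_sf(x)).
\]
Hence $R_s$ preserves order and mass, and is an $L^1$ contraction. It fixes $0$ and preserves every bound $\norm f_\infty\leq M$ with $M\geq2$. If $L=K\ell$ with $K\geq1$, and $\kappa=K^{-2}$, then
\begin{equation}\label{resid}
u=R_Lf\quad\text{implies}\quad u=R_\ell g\ \text{ for }\ g=\kappa f+(1-\kappa)u.
\end{equation}

\subsection{The Homogenized Resolvent}\label{ss:hom}
Let $\Phi=\mathrm{id}+\Psi$ with $\norm\Psi_{C^3(\R)}\leq c_0$, for a small $c_0(d)$. Define $z=\oR_{s,\Phi}f$ by $z-s^2\Delta\Phi(z)=f$. This is the fixed point problem
\[
z=\cG_sf+(\cG_s-1)\Psi(z),
\]
which is a contraction in $L^\infty$, also with the weights $e^{\pm\dist(\cdot,\Sigma)/2s}$ for any set $\Sigma$. Since $\Phi(z)=\cG_s(f+\Psi(z))$, for $\norm f_\infty\leq4$,
\begin{equation}\label{zreg}
s|\nabla z|+s^{3/2}[\nabla z]_{C^{1/2}}+s^2|\Delta z|\leq C.
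\end{equation}
If $\Psi$ is smooth and $|\Psi^{(k)}|\leq Z^{k-1}$ for $2\leq k\leq N$, then differentiating the fixed point problem gives $\norm{D^k\oR_{s,\Phi}}\leq CZ^{k-1}$ for $1\leq k\leq N$.

The first derivative is $(1-s^2\Delta\alpha)^{-1}$ with $\alpha=\Phi'(z)$. For any measurable $\alpha$ with $|\alpha-1|\leq c_0$, the dual equation
\begin{equation}\label{dual}
h-s^2\alpha\Delta h=\phi
\end{equation}
is the contraction $h=\cG_s(\phi/\alpha+(1-1/\alpha)h)$. By the maximum principle $\phi\mapsto h$ is a Markov operator, and it has exponential tails on scale $s$. In particular $\oR_{s,\Phi}$ preserves order and mass. If $|\phi|\leq1$ is supported in $B_s(x)$, then
\begin{equation}\label{hreg}
|h|+s|\nabla h|+s^2|\Delta h|\leq Ce^{-|\cdot-x|/2s}.
\end{equation}

\section{The Inductive Framework and Probabilistic Statement}\label{s:ind}

Fix the exponents
\[
a=10^{-4}/d,\quad\zeta=10^{-4}a,\quad N=800d/\zeta,\quad p=300d/a,\quad q=10^3dp/\zeta,
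\]
and define
\begin{gather*}
L_n=\exp((1+a)^n),\quad K_n=L_{n+1}/L_n=L_n^a,\quad\lambda_n=(\log L_n)^2,\quad M_n=3+1/\log L_n,\\
\delta_n=L_n^{-1/100}=K_n^{-100d},\quad\hd_n=K_n^{1/100}\delta_n,\quad\hat Z_n=K_n^{\zeta/4}L_n^\zeta,\quad W_n=K_n^{3\zeta/8}L_n^\zeta\leq K_n^{1/5000}.
\end{gather*}
Four more constants are chosen in the following order, depending only on $d$: a small $\tau>0$, a large $n_0$, a larger $n_1$, and a small $\eta$. Only indices $n\geq n_0$ are used. When the index is understood it is dropped, and $\ell=L_n$.

A quantity is \emph{negligible} if it is $O(\ell^{-k})$ for every $k$, and \emph{polynomial} if it is $O(\ell^C)$. The notation $A\lesssim B$ means that $A\leq C\ell^{C'\tau}B$ up to a negligible error, where $C'$ depends only on $d$. Powers of $\lambda$ are absorbed by this notation. The constant $\tau$ is taken so small that $\ell^{C'\tau}\leq K^{\zeta/10}$ in each of its finitely many uses.

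Write $Q^j_n(x)=B_{j\lambda^2\ell}(x)$ and $Q_n^+(x)=B_{\lambda^3\ell}(x)$. A pair $(F',f)$ is \emph{admissible} for $(x,n)$ if
\[
F'\in\mathcal F,\qquad F'=F(\cdot,\cdot,\omega)\ \text{on }Q^+_n(x)\times\R,\qquad\norm f_\infty\leq M_n.
\]
The resolvent, the diffusion and the Green function of such a pair are formed with $F'$. Given a deterministic function $\Phi_n$, define
\[
S_n=R_\ell-\oR_{\ell,\Phi_n}\quad\text{and}\quad X_n(x)=\sup_{\text{admissible}}\ \sup_{y\in Q_n^1(x)}[S_nf]_{\ell,y}.
\]
Let $Z_n(x)$ be the least $Z\geq1$ such that, for all admissible pairs, all $\norm w_\infty\leq1$ and all $2\leq k\leq N$,
\[
|D^kR_\ell(f)(w,\dots,w)|\leq Z^{k-1}\quad\text{on }Q^2_n(x).
\]
Always $X_n\leq C$, and $Z_n$ is polynomial. The bounds on the linearized diffusion are the following.

\begin{con}\label{con}
Fix $x_0$, $n$ and $\omega$. For every pair admissible for $(x_0,n)$ and every $y\in Q^5_n(x_0)$,
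\begin{gather}
\mathbf P_y\Big(\sup_{t\leq\mathsf e_\ell}|Y_t-y|\geq\lambda\ell\Big)\leq\exp(-\lambda^{3/4}),\label{c1}\\
G_\ell(x,y)\leq\ell^\tau|x-y|^{2-d}\quad\text{for }|x-y|\leq6\lambda\ell,\label{c2}\\
\int_{B_{3\lambda\ell}(y)}|\nabla_xG_\ell(x,y)|\,dx\leq\ell^{1+\tau}.\label{c3}
\end{gather}
\end{con}

The variables $X_n(x)$ and $Z_n(x)$, and the validity of Control~\ref{con} at $x$, are stationary and depend only on the flux in $Q_n^+(x)$. They are suprema of Borel functions over a standard Borel space, and so are measurable after completion.

\begin{thm}\label{t:ind}
Assume \eqref{steady}. There are smooth deterministic functions $\Phi_n$, equal to the identity for $n\leq n_1$, such that for every $n\geq n_0$:
\begin{enumerate}
\item[(a)] $\norm{\Phi_n-\Phi_{n-1}}_{C^3}\leq K_{n-1}\delta_{n-1}$, and $|\Phi_n^{(k)}|\leq L_n^{\zeta(k-1)}$ for $2\leq k\leq N$;
\item[(b)] Control~\ref{con} fails at $(0,n)$ with probability at most $\exp(-(\log L_n)^{5/4})$;
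\item[(c)] $\E Z_n(0)^q\leq L_n^{\zeta q}$;
\item[(d)] $\E X_n(0)^p\leq\delta_n^p$.
\end{enumerate}
\end{thm}

For $n_0\leq n\leq n_1$ these statements hold surely once $\eta$ is small. Indeed, $R_\ell-\cG_\ell$ and its derivatives are $O(\eta\ell^C)$. Brownian motion satisfies Control~\ref{con} with room to spare, and the bounds persist for $\eta\ell^2\ll1$ by the Neumann series in $\beta\cdot\nabla$. The step from $n\geq n_1$ to $n+1$ occupies Sections~\ref{s:lin}--\ref{s:err}. Observe that (a) keeps $\Phi_n$ in the class of Section~\ref{ss:hom}.

The rest of this section records consequences of (a)--(d) at one index $n$. A point $x$ is \emph{good} if Control~\ref{con} holds at $(x,n)$, $X_n(x)\leq\hd$ and $Z_n(x)\leq\hat Z$. Otherwise it is \emph{bad}. By Markov's inequality,
\begin{equation}\label{pbad}
\mathbb P(x\text{ is bad})\leq\ell^{-2d}.
\end{equation}
Among any $k\lambda^{4d}$ points of $\ell\Z^d$ there are $k$ whose balls $Q^+_n$ are at mutual distance at least one. A union bound therefore gives, for every ball of radius $K^3\ell$ and every integer $k\geq1$,
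\begin{equation}\label{count}
\mathbb P(\text{the ball contains at least }k\lambda^{4d}\text{ bad points of }\ell\Z^d)\leq2^{-k}.
\end{equation}

\begin{prop}\label{p:loc}
Assume Control~\ref{con} at $(x_0,n)$, and fix an admissible pair.
\begin{enumerate}
\item[(i)] Consider a derivative of order $k\leq N$ of $(F',f)\mapsto R_\ell f$ in bounded directions, one of which vanishes for $x$ outside a set $\Sigma$. Suppose that $\dist(y,\Sigma)\geq3k\lambda\ell$, and that $y\in Q^3_n(x_0)$ or $\Sigma\subset Q^3_n(x_0)$. Then the derivative at $y$ is at most a negligible multiple of $e^{-c\dist(y,\Sigma)/\ell^2}$. The same holds for $S_n$.
\item[(ii)] If $y\in Q_n^3(x_0)$, $\norm w_\infty$ is polynomial and $|w|\leq1$ on $B_{5\lambda\ell}(y)$, then
\[
|DR_\ell(f)w(y)|\lesssim\sup_{x\in B_{3\lambda\ell}(y)}[w]_{\ell,x}^{1/(d+2)}\lesssim1.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $|x-y|\geq3\lambda\ell$. If $x\in Q^4_n(x_0)$, stop the diffusion when it has moved a distance $\lambda\ell$. If $y\in Q^4_n(x_0)$, do the same after it reaches $\partial B_{2\lambda\ell}(y)$. In both cases \eqref{c1} and \eqref{crude} give $G_\ell(x,y)\leq C\ell^2\exp(-\lambda^{3/4})$. Taking the geometric mean with \eqref{crude},
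\begin{equation}\label{tail}
(G_\ell+|\nabla_xG_\ell|)(x,y)\,e^{c|x-y|/\ell^2}\quad\text{is negligible.}
\end{equation}

A derivative of order $k$ is given by \eqref{rep}. Its sources are sums of products of the directions and of lower derivatives, and each product contains the distinguished direction. By \eqref{crude} these sources are polynomial multiples of $e^{-c\dist(x,\Sigma)/\ell^2}$. Now induct on $k$, enlarging $Q^3_n$ by $3(N-k)\lambda\ell$. For each $x$ in \eqref{rep}, either the source is negligible by induction, or the kernel is negligible by \eqref{tail}. The homogenized resolvent is handled by the weighted contraction of Section~\ref{ss:hom}. This proves (i).

For (ii), \eqref{tail} allows $w$ to be restricted to $B_{5\lambda\ell}(y)$. By \eqref{c2} and \eqref{c3}, the kernel $k=\ell^{-2}G_\ell(\cdot,y)$ satisfies $\norm k_{1}+\ell\norm{\nabla k}_{1}\lesssim1$. Mollifying $w$ on scale $s\ell$, with $s\leq1$, thus changes $\int kw$ by $\lesssim s$. The mollified function is at most $Cs^{-d-1}[w]_{\ell,x}$ at $x$. Optimize in $s$.
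\end{proof}

\begin{prop}\label{p:int}
Suppose that $Z_n(x)\leq\hat Z$ and $X_n(x)\leq X$, where $X\geq\delta$. For admissible pairs with $\norm f_\infty\leq M_n-1/W$, for $y\in Q^1_n(x)$, $k\leq N$ and $\norm{w_i}_\infty\leq1$,
\[
[D^kS_n(f)(w_1,\dots,w_k)]_{\ell,y}\leq CXW^k.
\]
\end{prop}

\begin{proof}
By polarization take all $w_i=w$. For a test function $\phi$, the function $t\mapsto\ell^{-d}\int\phi\,S_n(f+tw/W)$ is bounded by $X$ on $[-1,1]$. Its $N$th derivative is at most $C(\hat Z/W)^N=C\delta$. Hence all its intermediate derivatives are at most $CX$.
\end{proof}

Since $M_n-M_{n+1}\gg1/W$, this proposition applies to all data bounded by $M_{n+1}$.

\section{Traps and the Green Function of the Linearized Diffusion}\label{s:lin}

Until the end of Section~\ref{s:err}, assume \eqref{steady}, fix $n\geq n_1$, and assume (a)--(d) for all indices up to $n$. This section proves (b) for $n+1$.

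Let $Y$ be the diffusion of any pair $(F',f)$ admissible for $(0,n+1)$. By \eqref{resid}, for each $j\leq n$ it is also the diffusion on scale $L_j$ of a pair $(F',f_j)$ with $\norm{f_j}_\infty\leq M_{n+1}$. All the balls considered below lie well inside $Q^+_{n+1}(0)$, so these pairs are admissible wherever they are used.

In the next two propositions the index is $j\leq n$, and $\ell=L_j$. Let $P^*$ and $\oP^*$ be the Markov operators dual to $DR_\ell(f_j)$ and $D\oR_{\ell,\Phi_j}(f_j)$. Thus $P^*\phi(y)=\mathbf E_y\phi(Y_{\mathsf e_\ell})$ and $\oP^*=(1-\ell^2\alpha\Delta)^{-1}$, where $\frac12\leq\alpha\leq2$.

\begin{prop}\label{p:step}
Let $y$ be within $\sqrt d\,\ell$ of a good point. Let $\phi$ be bounded with $\ell|\nabla\phi|+\ell^2|\nabla^2\phi|\leq1$, and let $\psi=P^*\phi$. Then
\[
P^*\psi(y)-\psi(y)\leq\ell^2\sup_{B_{2\lambda\ell}(y)}\alpha\Delta\phi+K^{-50}.
\]
\end{prop}

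\begin{proof}
With $r=(P^*-\oP^*)\phi$,
\[
P^*\psi-\psi=\ell^2P^*\oP^*(\alpha\Delta\phi)+P^*r.
\]
The probability measure $P^*\oP^*(y,\cdot)$ has negligible mass outside $B_{2\lambda\ell}(y)$, so it remains to bound $P^*r(y)$. On $B=B_{\lambda\ell}(y)$ one has $|r|\lesssim1$. Let $w=1_B\operatorname{sign}r$. The function $DS_j(f_j)w$ has integral zero, and so, by Propositions~\ref{p:loc}(i) and~\ref{p:int},
\[
\int_B|r|=\int(\phi-\phi(y))\,DS_j(f_j)w\lesssim\ell^d\hd W.
\]
Split $B$ at radius $s\ell$ and use \eqref{c2}. This gives $P^*|r|(y)\lesssim s^2+s^{2-d}\hd W$. Take $s^d=\hd W$.
\end{proof}

For a radius $R$, let $j$ be the index with $K_j^{1/2}L_j\leq R<K_{j+1}^{1/2}L_{j+1}$. Then $R\leq K^2\ell$. The ball $B_R(x)$ is \emph{regular} if at most $K^{1/100}$ points of $\ell\Z^d\cap B_{3R}(x)$ are bad. This event depends only on the flux in $B_{4R}(x)$, and by \eqref{count} it fails with probability at most $C\exp(-R^c)$.

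\begin{prop}\label{p:reg}
Let $U\subset B_1(0)$ be open, and let $\sigma$ be the exit time of $Y$ from $x+RU$. The following hold as $R\to\infty$, uniformly over regular balls $B_R(x)$.
\begin{enumerate}
\item[(i)] If $\phi\in C_c^2(\R^d)$ satisfies $\Delta\phi<0$ on $\overline U$, and $\phi_R=\phi((\cdot-x)/R)$, then $\mathbf E_y\phi_R(Y_\sigma)\leq\phi_R(y)+o(1)$, uniformly for $y\in x+RU$.
\item[(ii)] If $U=B_1(0)$, then $\mathbf P_x(\sigma\geq cR^2)\geq\frac14$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be the set of bad points of $\ell\Z^d\cap B_{3R}(x)$. Put $r_1=K^{1/8}\ell$ and $r_2=K^{1/4}\ell$. The components of the $r_2$-neighborhood of $H$ have diameter $o(R)$. By the strong Markov property at the exit from this neighborhood, it may be assumed that the starting point $y$ satisfies $\dist(y,H)\geq r_2$. Define
\[
\hat\phi=\phi_R+4\norm\phi_\infty\sum_{z\in H}\big(1+|\cdot-z|^2/r_1^2\big)^{-1/4}.
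\]
The summands are superharmonic because $d\geq3$. Moreover $\hat\phi(y)=\phi_R(y)+o(1)$, $\hat\phi\geq\norm\phi_\infty$ within $\sqrt d\,\ell$ of $H$, and $\lambda\ell|\nabla\hat\phi|+\ell^2|\nabla^2\hat\phi|=o(1)$. Let $\psi=P^*\hat\phi$. By \eqref{c1}, $\psi=\hat\phi+o(1)$ within $2\lambda\ell$ of any good point.

Let $t_0=0<t_1<\cdots$ be the times of an independent Poisson process of rate $\ell^{-2}$. Let $k^*$ be the first $k$ for which $t_k\geq\sigma$ or $\dist(Y_{t_k},H)\leq\sqrt d\,\ell$. Since $\ell^2/R^2\geq K^{-4}$, Proposition~\ref{p:step} shows that, until $k^*$, the sequence $\psi(Y_{t_k})$ is a supermartingale with drift at most $-c\ell^2/R^2$. In particular $\mathbf E_yk^*$ is polynomial. So, by \eqref{c1}, outside an event of negligible probability the path moves at most $\lambda\ell$ during each of the first $k^*$ steps. Then, whichever condition stops the chain, $\psi(Y_{t_{k^*}})\geq\phi_R(Y_\sigma)-o(1)$. Optional stopping proves (i).

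For (ii), take $\phi\geq0$ equal to $|y|^2$ on $B_2(0)$. Now $\psi(Y_{t_k})$ is nonnegative, starts at $o(1)$, has drift at most $C\ell^2/R^2$, and is at least $1-o(1)$ at $k^*$. Hence $k^*>c'R^2/\ell^2$ with probability at least $\frac12$. The law of large numbers for $t_k$ completes the proof.
\end{proof}

Apply (i) to standard barriers, perturbed by a small multiple of $-|y|^2$. For large regular balls $B_R(x)$ this has two consequences.
\begin{enumerate}
\item[(R1)] For $y,y'\in B_{R/2}(x)$, the diffusion from $y$ reaches $B_{R/200}(y')$ before leaving $B_R(x)$ with probability at least $c$. A finite net of targets gives the uniformity in $y'$.
\item[(R2)] For fixed $A\geq8$, the diffusion from $\partial B_{R/A}(x)$ reaches $\partial B_{R/A^2}(x)$ before $\partial B_R(x)$ with probability between $\frac12A^{2-d}$ and $2A^{2-d}$.
\end{enumerate}

\begin{prop}\label{p:green}
Statement (b) of Theorem~\ref{t:ind} holds for $n+1$.
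\end{prop}

\begin{proof}
Write $L=L_{n+1}$, $\lambda=\lambda_{n+1}$, $Q^i=Q^i_{n+1}(0)$ and $\Lambda=\log L$. Fix $A\geq8$ with $\log4/\log A\leq\tau/20$. Let $R_0=\Lambda^C$ with $C$ large. By \eqref{count}, outside an event of probability $L^Ce^{-\Lambda^2}$,
\begin{equation}\label{allreg}
B_R(x)\text{ is regular for all }x\in Q^7\text{ and all }R_0/\Lambda\leq R\leq\lambda^2L.
\end{equation}

\emph{Rays.} Irregular balls of smaller radius do occur, and the diffusion must be steered between them. For $y\in\Z^d$ and a unit vector $e$, consider the balls $B_{s_i}(y+r_ie)$, where
\[
r_0=\Lambda^{7/8},\qquad s_i=\Lambda^{-3/4}r_i,\qquad r_{i+1}=r_i+s_i/10,
\]
up to the first $i$ with $r_i\geq2AR_0$. There are $O(\Lambda^{3/4}\log\Lambda)$ of them, and their radii are at least $\Lambda^{1/8}$. If $n_1$ is large, they are therefore all regular with probability at least $\frac12$. Since $d\geq3$, there are $c\Lambda^{3/2}$ directions at mutual distance at least $20\Lambda^{-3/4}$, and the corresponding events are independent by \eqref{dep}. Thus, outside an event of probability $L^C\exp(-c\Lambda^{3/2})\leq\exp(-\Lambda^{5/4})$, statement \eqref{allreg} holds and every $y\in\Z^d\cap Q^7$ has a ray of regular balls. The rest of the proof is deterministic.

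Let $y\in Q^6$, and use the ray of a nearest lattice point. A diffusion with bounded drift follows a unit tube of length $Cr_0$ with probability at least $e^{-Cr_0}$. By (R1), it passes from $B_{s_i/100}$ to the next such ball on the ray, in either direction, with probability at least $c$. The last of these balls is reached from $B_{R_0}(y)$ by $O(\log\Lambda)$ uses of (R1) and \eqref{allreg}. So each of the following has probability at least $\pi=\exp(-C\Lambda^{7/8})=L^{-o(1)}$:
\begin{gather}
\text{from }\partial B_2(y),\text{ to reach }\partial B_{AR_0}(y)\text{ before }\overline B_1(y);\label{out}\\
\text{from }\overline B_{R_0}(y),\text{ to reach }B_1(y)\text{ before leaving }B_{12AR_0}(y).\label{in}
\end{gather}

\emph{The proof of \eqref{c1}.} By Proposition~\ref{p:reg}(ii), the diffusion from any $x\in Q^7$ is killed before leaving $B_L(x)$ with probability at least $c$. Iterating, the probability in \eqref{c1} is at most $Ce^{-c\lambda}$ for $y\in Q^6$. In particular \eqref{tail} holds on scale $L$ for $y\in Q^5$.

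\emph{The proof of \eqref{c2}.} Let $y\in Q^5$ and $\Sigma_i=\partial B_{A^iR_0}(y)$ for $0\leq i\leq I$, where $I$ is maximal with $A^IR_0\leq\lambda^2L$. Put $\theta=4A^{2-d}\leq\frac12$. By (R2), $\theta^i$ is a supermartingale along the successive spheres visited. Hence the diffusion from $\Sigma_i$ reaches $\Sigma_0$ before $\Sigma_I$ with probability at most $\theta^i$.

The function $G_L(\cdot,y)$ is negligible on $\Sigma_I$. Let $G^*$ be its maximum on $\partial B_1(y)$. Then $G_L(\cdot,y)\leq\theta^iG^*$ on and outside $\Sigma_i$, up to a negligible error. Stopping at $\partial B_2(y)$ and using \eqref{out} gives $G^*\leq C+(1-\pi/2)G^*$, so that $G^*\leq C/\pi$. Since $4^I\leq L^{\tau/10}$,
\begin{equation}\label{upper}
G_L(x,y)\leq L^{\tau/5}|x-y|^{2-d}\quad\text{for }|x-y|\leq6\lambda L.
\end{equation}

\emph{The proof of \eqref{c3}.} Let $h=G_L(\cdot,y)$, and suppose that $r=|x_0-y|\in[100A^2R_0,3\lambda L]$. Let $G'$ be the Green function, without killing, of $Y$ in $B'=B_{r/2}(x_0)$. Let $B''=B_{r/8A^2}(x_0)$ and $x\in B''$. On its way out of $B'$, the diffusion from $x_0$ crosses a sphere $\partial B_{A^iR_0}(x)$ with radius between $r/8A^2$ and $r/8A$. By (R2) and \eqref{in}, it then descends to $B_1(x)$ inside $B'$ with probability at least $(A^{2-d}/2)^i\pi$. Hence
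\[
G'(x_0,x)\geq L^{-\tau/5}r^{2-d}\quad\text{for }x\in B''.
\]
On $B'$ one has $(\Delta+\beta\cdot\nabla)h^2\geq2|\nabla h|^2$, so It\^o's formula gives $\int G'(x_0,\cdot)|\nabla h|^2\leq\sup_{B'}h^2$. With \eqref{upper} and the Cauchy--Schwarz inequality, $\int_{B''}|\nabla h|\leq CL^{3\tau/10}r$. Cover each dyadic shell about $y$ by boundedly many such balls, and sum. The remaining ball of radius $100A^2R_0$ contributes at most $CR_0^2L^{\tau/5}$, by \eqref{crude} and \eqref{upper}.
\end{proof}

\section{Smoothness of the Resolvent}\label{s:smo}

From now on $\ell=L_n$, $L=L_{n+1}$, $K=K_n$ and $\kappa=K^{-2}$. Write $Q^i=Q^i_{n+1}(0)$ and $\Gamma=\ell\Z^d\cap Q^5$, so that $\#\Gamma\leq K^{d+1}$. Define
\[
Z^*=\hat Z\vee\max_{y\in\Gamma}Z_n(y)\quad\text{and}\quad X^*=\hd\vee\max_{y\in\Gamma}X_n(y).
\]
Let $\mathcal E$ be the event that Control~\ref{con} holds at $(0,n+1)$ and at $(y,n)$ for every $y\in\Gamma$, and that at most $\lambda^{5d}$ points of $\Gamma$ are bad. By (b), Proposition~\ref{p:green} and \eqref{count}, the probability of $\mathcal E^c$ is negligible.

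\begin{prop}\label{p:smo}
On $\mathcal E$ one has $Z_{n+1}(0)\leq K^{\zeta/4}Z^*$. Consequently (c) holds for $n+1$.
\end{prop}

\begin{proof}
Fix a pair admissible for $(0,n+1)$, and let $u$ and $g$ be as in \eqref{resid}. Write $P=DR_\ell(g)$, $\oP=D\oR_{\ell,\Phi_n}(g)$ and $P_L=DR_L(f)$. The linear resolvent identity gives
\[
\cJ:=(1-(1-\kappa)P)^{-1}=1+(K^2-1)P_L.
\]
All functions below are polynomially bounded on $\R^d$. By Proposition~\ref{p:loc}, their values outside $Q^4$ have a negligible effect in $Q^3$. Set $\tilde Z=K^{\zeta/8}Z^*$. The main estimate is that, for $2\leq i\leq N$ and $\norm{w_j}_\infty\leq1$,
\begin{equation}\label{key}
r=D^iR_\ell(g)(w_1,\dots,w_i)\quad\text{satisfies}\quad|\cJ r|\lesssim\tilde Z^{i-1}\ \text{ on }Q^3.
\end{equation}

\emph{The proof of \eqref{key}.} If $i-1\geq16/\zeta$, then $|\cJ r|\lesssim K^2(Z^*)^{i-1}\leq\tilde Z^{i-1}$. For smaller $i$ the factor $K^2$ must be removed. Let $\overline r$ be the corresponding derivative of $\oR_{\ell,\Phi_n}$. Differentiating the homogenized equation shows that $\overline r=\ell^2\Delta\psi$, where $|\overline r|+|\psi|\leq C\hat Z^{i-1}$. With $\oP=(1-\ell^2\Delta\alpha)^{-1}$, put $\chi=\overline r-\psi/\alpha$. Then $\oP\chi=-\psi/\alpha$, that is, $\overline r=(1-\oP)\chi$. Therefore
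\begin{equation}\label{param}
\cJ r=\chi-\kappa\cJ P\chi+e+(1-\kappa)\cJ Pe,\qquad e=DS_n(g)\chi+D^iS_n(g)(w_1,\dots,w_i).
\end{equation}
The first three terms are $\lesssim(Z^*)^{i-1}$ on $Q^3$, and $|Pe|\lesssim(Z^*)^{i-1}$ on $Q^4$.

In the present range of $i$ one has $W^i\leq K^3\hat Z^{i-1}$. Near a good point, Proposition~\ref{p:int} thus bounds the weak norms of $e$ by $C\hd K^3\hat Z^{i-1}$. By Proposition~\ref{p:loc}(ii),
\[
|Pe|\lesssim K^{-50}(Z^*)^{i-1}\quad\text{within }\sqrt d\,\ell\text{ of a good point of }\Gamma.
\]
The rest of $Q^4$ is covered by $\lambda^{5d}$ balls $B$ of radius $\sqrt d\,\ell$. For each of them $K^2P_L1_B\lesssim1$ on $Q^3$, by \eqref{c2} on scale $L$. So the last term of \eqref{param} is also $\lesssim(Z^*)^{i-1}$, which proves \eqref{key}.

\emph{Conclusion.} Let $\norm w_\infty\leq1$, and let $u_k$ be the $k$th Taylor coefficient of $t\mapsto R_L(f+tw)$ at $0$. Put $g_1=\kappa w+(1-\kappa)u_1$, and $g_k=(1-\kappa)u_k$ for $k\geq2$. By \eqref{resid}, for $k\geq2$,
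\[
u_k=\cJ\sum_{i=2}^k\frac1{i!}\sum_{k_1+\dots+k_i=k}D^iR_\ell(g)(g_{k_1},\dots,g_{k_i}).
\]
The claim is that $|u_k|\lesssim\tilde Z^{k-1}$ on $Q^{3-k/N}$. For $k=1$ this is Proposition~\ref{p:loc}(ii). For $k\geq2$, restrict each $g_{k_j}$ to $Q^{3-(k-1)/N}$. By Proposition~\ref{p:loc}(i) on both scales, this changes $u_k$ negligibly on $Q^{3-k/N}$. The claim follows from \eqref{key}, because $(i-1)+\sum_j(k_j-1)=k-1$. Hence $Z_{n+1}(0)\leq K^{\zeta/4}Z^*$.

Since $Z_{n+1}$ is polynomial and $\mathbb P(\mathcal E^c)$ is negligible,
\[
\E Z_{n+1}(0)^q\leq K^{\zeta q/4}(K^{\zeta q/4}+K^{d+1})\ell^{\zeta q}+1\leq L^{\zeta q}.\qedhere
\]
\end{proof}

\section{The Effective Nonlinearity and the Contraction of the Error}\label{s:err}

\subsection{The Definition of $\Phi_{n+1}$}
For $y\in\ell\Z^d$, let $I_y$ be the indicator of $y+\ell[-\frac12,\frac12)^d$, and define
\[
\Xi_y(h,g)=\ell^{-d}\int_0^1\!\int h\,DS_n(tg)(I_yg)\,dx\,dt.
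\]
This is linear in $h$, and it vanishes for constant $h$ by conservation of mass. Since $S_n0=0$, for bounded integrable $h$,
\begin{equation}\label{decomp}
\int h\,S_ng=\ell^d\sum_{y\in\ell\Z^d}\Xi_y(h,g).
\end{equation}
Suppose that Control~\ref{con} holds at $(y,n)$, that $Z_n(y)\leq\hat Z$, and that $\ell|\nabla h(x)|\leq(1+|x-y|/\ell)^2$. Subtract $h(y)$ from $h$, and apply Propositions~\ref{p:loc}(i) and~\ref{p:int}. For admissible pairs with $\norm g_\infty\leq M_n-1/W$ this gives
\begin{equation}\label{xi}
\norm{D_g^k\Xi_y(h,g)}\lesssim(\hd\vee X_n(y))W^{k+1}\quad\text{for }0\leq k\leq N-1.
\end{equation}
It also shows that these quantities are negligibly affected by the values of the directions outside $B_{3N\lambda\ell+\sqrt d\ell}(y)$. Integrating along segments, $\Xi_y(h,g)$ changes negligibly if $g$ is modified outside this ball, or if one admissible flux is replaced by another.

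Let $\theta(x)=(x-y)/\ell$. For $|\rho|\leq M_{n+1}+1/W$ and $b\in\R^d$ with $|b|\leq K^{-1/2}$, consider the reference state
\[
g_{y,\rho,b}=R_\ell\big(\rho+b\cdot\theta\,1_{Q^1_n(y)}\big).
\]
Using the flux $F1_{Q_n^+(y)}$ throughout, define for good $y$
\[
\xi^i(y,\rho)=\Xi_y(\theta_i,g_{y,\rho,0}),\quad\xi^{ij}(y,\rho)=\partial_{b_j}\Xi_y(\theta_i,g_{y,\rho,b})\big|_{b=0},\quad\tilde\xi^{ij}(y,\rho)=\tfrac12\Xi_y(\theta_i\theta_j,g_{y,\rho,0}).
\]
Set these equal to zero for bad $y$. They are stationary in $y$ and depend only on the flux in $Q_n^+(y)$. By \eqref{xi} and the chain rule, each of them, written $\xi$, satisfies
\begin{equation}\label{xib}
|\partial_\rho^k\xi|\lesssim\hd W^{k+2}\quad\text{for }0\leq k\leq N-2.
\end{equation}
The construction commutes with signed permutations of the coordinates about $y$. So \eqref{sym} gives scalar functions $\sigma_1$ and $\sigma_2$ with
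\begin{equation}\label{means}
\E\xi^i(y,\rho)=0,\qquad\E\xi^{ij}(y,\rho)=\sigma_1(\rho)1_{i=j},\qquad\E\tilde\xi^{ij}(y,\rho)=\sigma_2(\rho)1_{i=j}.
\end{equation}
This is the only use of isotropy.

Put $\Theta_0(\rho)=(1-\kappa)(\sigma_2(\rho)-\int_0^\rho\sigma_1)$ for $|\rho|\leq M_{n+1}+1/W$, and extend it by zero. Let $\Theta$ be its mollification on scale $s=K^{-\zeta/8}/W$, by a smooth kernel supported in $[-1,1]$ whose moments of orders $1$ to $N$ vanish. Define
\[
\Phi_{n+1}=\Phi_n+\Theta.
\]
By \eqref{xib} with $k=0$, one has $|\Theta^{(k)}|\lesssim\hd W^2s^{-k}$ for all $k\leq N$. Since $s^{-1}=K^{\zeta/2}\ell^\zeta$, this proves (a) for $n+1$. By \eqref{xib} with $k=N-2$,
\begin{equation}\label{moll}
|\Theta-\Theta_0|\lesssim\hd W^2(sW)^{N-2}\leq K^{-1}\hd\quad\text{on }[-M_{n+1},M_{n+1}].
\end{equation}

\subsection{A Comparison without Cancellations}
Fix a pair admissible for $(0,n+1)$, and let $u$ and $g$ be as in \eqref{resid}. Define
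\[
z=\oR_{\ell,\Phi_n}g,\qquad e=u-z=S_ng,\qquad v=\oR_{L,\Phi_n+\Theta}f.
\]
Inserting $g=\kappa f+(1-\kappa)(z+e)$ in the equation for $z$ gives $z-L^2\Delta\Phi_n(z)=f+(K^2-1)e$. Therefore
\begin{equation}\label{diff}
(z-v)-L^2\Delta(\Phi_n(z)-\Phi_n(v))=(K^2-1)e-L^2\Delta\Theta(v).
\end{equation}
For use in Section~\ref{s:hom}, the next proposition allows any $L=K\ell$ with $K_n\leq K\leq K_n^3$, and any $\Theta$ with $\norm\Theta_{C^3}\leq2K_n\delta_n$.

\begin{prop}\label{p:rough}
Suppose that every point of $\ell\Z^d\cap B_{\lambda^2L}(x)$ satisfies Control~\ref{con} and $X_n\leq X^*$, where $X^*\geq\hd$. Suppose that at most $\lambda^{5d}$ of these points are bad. Then, with $\varpi=K(X^*)^{1/(d+2)}$,
\begin{gather}
L^{-d}\int_{B_L(x)}|z-v|\lesssim K^2\hd+K^{-1}X^*,\label{r1}\\
|z-v|(x)\lesssim\varpi\quad\text{and}\quad|u-R_\ell v|(x)\lesssim K^{-2}+\varpi.\label{r2}
\end{gather}
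\end{prop}

\begin{proof}
Solve \eqref{dual} with $s=L$, with $\phi=1_{B_L(x)}\operatorname{sign}(z-v)$, and with $\alpha$ the difference quotient of $\Phi_n$ between $z$ and $v$. Test \eqref{diff} with $h$. By \eqref{hreg}, $|\int he|\lesssim L^d\hd+\ell^dX^*$, and the term containing $\Theta$ is at most $CL^dK_n\delta$. Since $K^{2-d}\leq K^{-1}$, this proves \eqref{r1}.

In particular $\ell^{-d}\int_{B_L(x)}|z-v|\lesssim\varpi^{d+2}$. The function $z-v$ is bounded and has Lipschitz constant $C/\ell$, which gives the first bound in \eqref{r2}. Finally,
\[
g-v=\kappa(f-u)+e+(z-v),
\]
and the weak norms of $e+(z-v)$ on scale $\ell$ near $x$ are $\lesssim\varpi^{d+2}$. Integrate $DR_\ell$ along the segment from $v$ to $g$, and apply Proposition~\ref{p:loc}(ii).
\end{proof}

\subsection{The Cancellation}
Return to $K=K_n$, and write $M=M_{n+1}$. For each of the fields $\xi$ and each $k\leq3$, define
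\[
J_k(\rho)=\int\Big|K^{-d}\sum_{y\in\Gamma}\cG_L(x-y)\,\partial_\rho^k(\xi-\E\xi)(y,\rho)\Big|\,dx.
\]
Let $\mathcal E'$ be the event that $\sum_{k\leq2}J_k(-M)+\int_{-M}^MJ_3\leq K^{-7/5}\hd$ for all these fields.

\begin{prop}\label{p:conc}
The probability that $\mathcal E'$ fails is negligible.
\end{prop}

\begin{proof}
The random variables in $J_k$ are $\lesssim\hd W^5$. The region $x\notin Q^6$ contributes negligibly, and the terms with $|x-y|\leq\ell$ contribute $\lesssim K^{-2}\hd W^5$. For the other terms, since $d\geq3$,
\[
K^{-2d}\sum_{|x-y|>\ell}\cG_L(x-y)^2\leq CL^{-2d}K^{-4}\sum_{k\in\Z^d\setminus\{0\}}|k|^{4-2d}e^{-|k|/K}\leq CL^{-2d}K^{-3}.
\]
Split $\Gamma$ into $\lambda^{4d}$ families, in each of which the variables are independent. The inequalities of Hoeffding and Minkowski give $\norm{J_k(\rho)}_{L^t(\Omega)}\lesssim\sqrt t\,K^{-3/2}\hd W^5$ for every $t\geq1$. Apply Markov's inequality with $t$ arbitrarily large.
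\end{proof}

\begin{prop}\label{p:err}
On $\mathcal E\cap\mathcal E'\cap\{Z^*=\hat Z\}$ one has $X_{n+1}(0)\leq K^{-1/6}X^*$. Consequently (d) holds for $n+1$.
\end{prop}

\begin{proof}
Call a quantity an \emph{error} if it is $\lesssim K^{-1/5}X^*$. Proposition~\ref{p:rough} applies at every point of $Q^3$, and
\begin{equation}\label{absorb}
\hd\varpi\leq K\hd^{1/(d+2)}X^*\leq K^{-40}X^*.
\end{equation}
Let $x\in Q^1$, and let $\phi$ be supported in $B_L(x)$ with $L|\nabla\phi|\leq1$. It suffices to show that $L^{-d}\int\phi(u-v)$ is an error.

Solve \eqref{dual} with $s=L$ and $\alpha=\Phi_n'(v)$. By \eqref{zreg}, $L^2\Delta h=(h-\phi)/\alpha$ is Lipschitz on scale $L$. The Schauder estimates give
\begin{equation}\label{sch}
L|\nabla h|+L^2|\nabla^2h|+L^{5/2}[\nabla^2h]_{C^{1/2}}+L^3|\nabla\Delta h|\leq C,
\end{equation}
and $h$ and these derivatives are negligible outside $Q^2$. Testing \eqref{diff} with $h$,
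\begin{multline}\label{main}
\int\phi(u-v)=\int\phi e+L^2\int\Delta h\,\big(\Phi_n(z)-\Phi_n(v)-\alpha(z-v)\big)\\
+(K^2-1)\int he-L^2\int\Delta h\,\Theta(v).
\end{multline}
Divide by $L^d$. In \eqref{decomp}, applied to $\phi$ or to $h$, the points outside $Q^{5/2}$ contribute negligibly by Proposition~\ref{p:loc}(i). Since $\ell|\nabla\phi|\leq K^{-1}$, the first term of \eqref{main} is $\lesssim K^{-1}WX^*$ by \eqref{xi}. The second is quadratic in $z-v$, and so is $\lesssim K^2\hd\varpi+K^{-1}X^*$ by \eqref{r1} and \eqref{r2}. Both are errors.

\emph{Reduction to local terms.} The third term is $(K^2-1)K^{-d}\sum_y\Xi_y(h,g)$. By \eqref{xi}, the bad points contribute $\lesssim K^{1-d}WX^*$. At the good points make the following substitutions.
\begin{enumerate}
\item Replace $h$ by its Taylor polynomial of degree two at $y$. By \eqref{sch} and \eqref{xi}, the total cost is $\lesssim K^2K^{-5/2}\hd W$.
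\item Replace $g$ by $g_{y,\rho,b}$ with $\rho=v(y)$ and $b=\ell\nabla v(y)$. By \eqref{r2}, \eqref{zreg} and Proposition~\ref{p:loc}(ii), these differ by $\lesssim K^{-3/2}+\varpi$ on $B_{C\lambda\ell}(y)$. The total cost is $\lesssim K\hd W^2(K^{-3/2}+\varpi)$.
\item Replace the flux $F'$ by $F1_{Q_n^+(y)}$, at negligible cost.
\item Expand in $b=O(K^{-1})$, to first order for the linear part of $h$ and to order zero for the quadratic part. The total cost is $\lesssim K^{-1}\hd W^3$.
\end{enumerate}
By \eqref{absorb} all these costs are errors. Summing over repeated indices, and evaluating $h$ and $v$ at $y$, the third term becomes
\begin{equation}\label{sum}
(1-\kappa)K^{-d}\sum_{y\in\Gamma}\Big(K\,L\partial_ih\;\xi^i(y,v)+L^2\partial_ih\,\partial_jv\;\xi^{ij}(y,v)+L^2\partial_{ij}h\;\tilde\xi^{ij}(y,v)\Big).
\end{equation}

\emph{The fluctuations.} The functions $h$ and $v$ are random, so the estimate must be uniform in them. Writing $\psi=\cG_L(\psi-L^2\Delta\psi)$ shows that every bounded $\psi$ satisfies
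\begin{equation}\label{uni}
\Big|K^{-d}\sum_{y\in\Gamma}\psi(y)\,\partial^k_\rho(\xi-\E\xi)(y,\rho)\Big|\leq\norm{\psi-L^2\Delta\psi}_\infty J_k(\rho).
\end{equation}
Separate the dependence on $v$ by Taylor's formula. With $\xi^\circ=\xi-\E\xi$,
\[
\xi^\circ(y,v)=\sum_{k\leq2}\frac{(v+M)^k}{k!}\partial_\rho^k\xi^\circ(y,-M)+\frac12\int_{-M}^M(v-\rho)_+^2\,\partial_\rho^3\xi^\circ(y,\rho)\,d\rho.
\]
In the first term of \eqref{sum}, the resulting coefficients $\psi$ are $L\partial_ih$ times $(v+M)^k$ or $(v-\rho)_+^2$. By \eqref{zreg} and \eqref{sch} they satisfy $|\psi|+L^2|\Delta\psi|\leq C$. So, on $\mathcal E'$, the fluctuation of this term is at most $CK\cdot K^{-7/5}\hd$.

In the other two terms the coefficients are bounded in $C^{1/2}$ on scale $L$. Mollify them on scale $K^{-1/2}L$, at cost $\lesssim K^{-1/4}\hd W^5$. Then \eqref{uni} again gives $CK\cdot K^{-7/5}\hd$. Thus all the fluctuations are errors.

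\emph{The means.} By \eqref{means}, what remains of \eqref{sum} is a Riemann sum. Up to $\lesssim K^{-1/2}\hd W^3$, it equals
\[
(1-\kappa)L^{2-d}\int\big(\sigma_1(v)\nabla h\cdot\nabla v+\sigma_2(v)\Delta h\big)=L^{2-d}\int\Delta h\,\Theta_0(v).
\]
By \eqref{moll} this cancels the last term of \eqref{main}, up to an error. Hence $X_{n+1}(0)\leq K^{-1/6}X^*$.

Finally, $\mathbb P(Z^*>\hat Z)\leq K^{d+1-\zeta q/4}\leq\delta^{2p}$ by (c). Since $X_{n+1}\leq C$ and $\delta_{n+1}=K^{-1/100}\delta$,
\[
\E X_{n+1}(0)^p\leq K^{-p/6}(K^{p/100}+K^{d+1})\delta^p+C\delta^{2p}\leq\delta_{n+1}^p.\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{t:ind}.

\section{The Rate of Homogenization and the Steady States}\label{s:hom}

By (a), the functions $\Phi_n$ converge to a limit $\Phi$ with $\norm{\Phi-\Phi_n}_{C^3}\leq2K_n\delta_n$. Write $\oR_s=\oR_{s,\Phi}$. Let $\Omega_n$ be the event that, for every $k\geq n$, all points of $L_k\Z^d\cap B_{L_k^2}(0)$ are good at index $k$. By \eqref{pbad},
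\begin{equation}\label{omega}
\mathbb P(\Omega_n^c)\leq CL_n^{-d},
\end{equation}
so the increasing union of these events has full probability.

\begin{proof}[Proof of Theorem~\ref{t:ell}]
Let $\omega\in\Omega_n$, $\ell=L_n$, $L_{n+1}\leq L\leq L_{n+2}$ and $|y|\leq\ell^2/2$. For $f:\R^d\to[0,1]$, put $v=\oR_Lf$. Proposition~\ref{p:rough} applies with $X^*=\hd$ and $\Theta=\Phi-\Phi_n$, and then $\varpi\leq K_n^{-40}$. Since $|\nabla v|\leq C/L$, Proposition~\ref{p:loc}(ii) allows $v$ to be replaced by the constant $v(y)$ in the second bound of \eqref{r2}, at cost $\lesssim K_n^{-1}$. Together with \eqref{r1} and the weak bound on $e$, this gives
\begin{equation}\label{final}
\big|R_Lf(y)-(R_\ell\rho)(y)\big|\leq K_n^{-1/2}\ \text{ for }\rho=v(y),\qquad[R_Lf-v]_{L,y}\leq K_n^{-1}.
\end{equation}

Take $f=\rho$ constant, so that $v=\rho$, and take $L=L_{n+1}$. It follows that $R_{L_n}\rho$ converges, locally uniformly in $y$ and uniformly in $\rho$. Define $m(\cdot,\rho)$ to be the limit. On $\Omega_n$,
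\begin{equation}\label{mrate}
|m(y,\rho)-(R_{L_n}\rho)(y)|\leq2K_n^{-1/2}\quad\text{for }|y|\leq L_n^2/2.
\end{equation}
The theorem follows from \eqref{final} and \eqref{mrate} by rescaling, with $L=1/\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lio}]
The fields $R_{L_n}\rho$ are stationary, continuous in $(y,\rho)$ and nondecreasing in $\rho$. Taking expectations in their equation shows that they have mean $\rho$. These properties pass to $m$, and the equation becomes $\Delta m=\Div F(x,m)$ in the limit.

Conversely, a solution $u:\R^d\to[0,1]$ of this equation satisfies $u=R_Lu$ for every $L$. By Theorem~\ref{t:ell}, $u(y)-m(y,\oR_Lu(y))\to0$ for each $y$ as $L\to\infty$. By \eqref{zreg}, a subsequence of $\oR_Lu$ converges locally uniformly to a constant $\rho$. Hence $u=m(\cdot,\rho)$.
\end{proof}

\section{The Parabolic Equation}\label{s:par}

The following form of the Crandall--Liggett theorem \cite{CL} will be used. Suppose that an accretive operator $\mathcal A$ on a Banach space has resolvents $J_h=(1+h\mathcal A)^{-1}$ defined on the closure of its domain. Then $J_{t/k}^k$ converges there to a contraction semigroup $T_t$, and
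\begin{equation}\label{cl}
\norm{T_tf-J_{t/k}^kf}\leq2tk^{-1/2}\norm{\mathcal Af}
\end{equation}
for $f$ in the domain. For the equations considered here, $T_tf$ is the unique bounded weak solution.

\subsection{Data in Local Equilibrium}
Write $\cM^\epsilon f(x)=m(x/\epsilon,f(x))$ for $f:\R^d\to[0,1]$.

\begin{prop}\label{p:prep}
Assume \eqref{steady}. Almost surely, for every compactly supported $u_0:\R^d\to[0,1]$, the conclusion of Theorem~\ref{t:par} holds for the solution of \eqref{par} started from $\cM^\epsilon u_0$.
\end{prop}

\begin{proof}
By Theorem~\ref{t:ell}, $\cM^\epsilon\rho\rightharpoonup\rho$ for constants $\rho$. Suppose that $f^\epsilon\to f$ and $g^\epsilon\to g$ in $L^1_{\rm loc}$. Comparison with simple functions, and the monotonicity of $m$, give
\begin{equation}\label{meps}
\cM^\epsilon f^\epsilon\rightharpoonup f\quad\text{and}\quad|\cM^\epsilon f^\epsilon-\cM^\epsilon g^\epsilon|=\cM^\epsilon(f^\epsilon\vee g^\epsilon)-\cM^\epsilon(f^\epsilon\wedge g^\epsilon)\rightharpoonup|f-g|.
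\end{equation}

Let $J_h^\epsilon$ and $J_h$ be the resolvents in $L^1(\R^d)$ of \eqref{par} and of the homogenized equation. If $f^\epsilon\rightharpoonup f$, then $J_hf^\epsilon\to J_hf$ locally uniformly, by \eqref{zreg} and uniqueness. Theorem~\ref{t:ell} is uniform in the data, so $J_h^\epsilon f^\epsilon-\cM^\epsilon J_hf\to0$ in $L^1_{\rm loc}$. By iteration,
\begin{equation}\label{iter}
(J_h^\epsilon)^k\cM^\epsilon u_0-\cM^\epsilon J_h^ku_0\to0\quad\text{in }L^1_{\rm loc}.
\end{equation}
The function $\cM^\epsilon u_0-J_h^\epsilon\cM^\epsilon u_0$ has integral zero, and its positive part vanishes off the support of $u_0$. So its $L^1(\R^d)$ norm has limit superior at most $2\norm{u_0-J_hu_0}_1$, which tends to zero with $h$.

For either equation, \eqref{cl} applied to $J_hf$ gives
\[
\norm{T_tf-J_{t/k}^kf}_1\leq\big(2+2th^{-1}k^{-1/2}\big)\norm{f-J_hf}_1.
\]
Combine this with \eqref{meps} and \eqref{iter}. Let $\epsilon\to0$, then $k\to\infty$, and then $h\to0$.
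\end{proof}

\subsection{Relaxation to Local Equilibrium}
Now let $T_t$ be the semigroup of \eqref{eq}, acting on stationary fields with values in $[0,1]$. Use the norm $\norm f=\E|f(0)|$. The maps $T_t$, $R_s$ and $\oR_s$ preserve order and mean, and are therefore contractions. Write $\cM=\cM^1$.

\begin{prop}\label{p:relax}
Assume \eqref{steady}. For each $\rho\in[0,1]$, $\norm{T_t\rho-m(\cdot,\rho)}\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
There is $c>0$ such that, for large $s$ and all stationary $f$ and $g$,
\begin{equation}\label{three}
\begin{gathered}
\norm{R_sf-\cM\oR_sf}+\E[R_sf-\oR_sf]_{s,0}\leq s^{-c},\\
\norm{\oR_sf-\oR_sg}\leq C\,\E[f-g]_{s,0},\qquad\norm{\cM f-\cM g}\leq C\norm{f-g}^c.
\end{gathered}
\end{equation}
The first bound follows from \eqref{omega}--\eqref{mrate}, and the second by duality from \eqref{hreg}. For the third, \eqref{mrate} and Proposition~\ref{p:loc}(ii) give $\norm{\cM f-\cM g}\leq K_n\norm{f-g}+CK_n^{-1/2}$ for all large $n$; optimize in $n$.

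\emph{One step.} Let $b>0$ be small. For large $s$ and stationary $g$, put
\[
K=s^b,\quad r=s/K^2,\quad j=\lceil K^6\rceil,\quad t=jr^2,\quad s'=K^{1/2}s,\quad g'=\oR_r^j\oR_sg.
\]
By \eqref{cl}, $\norm{T_tR_sg-R_r^jR_sg}\leq C/K$. In $R_r^jR_sg$, replace each resolvent except the outermost by its homogenized version, starting from the innermost. Then replace the outermost by $\cM\oR_r$. By \eqref{three} each replacement costs at most $CK^Cs^{-c^2}$. Hence $\norm{T_tR_sg-\cM g'}\leq C/K$ if $b$ is small.

For $z=\oR_rf$, test the equation with $z$ and with $\Phi(z)-\Phi(f)$. This gives
\[
r^2\E|\nabla\Phi(z)|^2\leq\E f^2-\E z^2\quad\text{and}\quad r^{-2}\E(z-f)^2+\E|\nabla\Phi(z)|^2\leq\E|\nabla\Phi(f)|^2.
\]
Therefore $\E|\nabla\Phi(g')|^2\leq1/t$, and $\norm{g'-\oR_{s'}g'}\leq s'/\sqrt t\leq K^{-1/2}$. Using \eqref{three} again, for some $c'>0$,
\[
\norm{T_tR_sg-R_{s'}g'}\leq s^{-c'}.
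\]

\emph{Iteration.} Let $\E g=\rho$. Repeating the step produces times $t_k$, scales $s_k\to\infty$ and fields $g_k$ with $\norm{T_{t_k}R_sg-R_{s_k}g_k}\leq Cs^{-c'}$. Each $g_k$ is obtained from $g$ by homogenized resolvents, the last of which has a scale tending to infinity.

Suppose that $f-\rho=\Div H$ with $H$ stationary and square integrable. Then $z=\oR_rf$ satisfies $z-\rho=\Div H'$ for $H'=H+r^2\nabla\Phi(z)$, and
\[
\E|H'|^2+r^2\E(z-\rho)^2\leq\E|H|^2.
\]
So $g_k\to\rho$ whenever $g$ is a bounded field of this form. By the ergodic theorem such fields are dense among those of mean $\rho$: subtract from $g-\rho$ its average over a large ball. By contraction, $g_k\to\rho$ in general, and so $R_{s_k}g_k\to m(\cdot,\rho)$. Since $m(\cdot,\rho)$ is fixed by $T_t$,
\begin{equation}\label{relax}
\lim_{t\to\infty}\norm{T_tR_sg-m(\cdot,\rho)}\leq Cs^{-c'}\quad\text{whenever }\E g=\rho.
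\end{equation}

\emph{The initial layer.} Let $u(t)=T_t\rho$, fix $h\in[0,1]$, and put $w(t)=u(t+h)-u(t)$. This solves a linear forward equation with a bounded stationary drift. Partition $\R^d$ into translates of a cube $U$ of side $R$. The Gaussian lower bound at time one gives
\[
\norm{w(t)}-\norm{w(t+1)}\geq c_R\,\E\min\Big(\int_Uw(t)_+,\int_Uw(t)_-\Big),
\]
so the right side tends to zero. By \eqref{eq}, the integral of $w(t)$ against a smooth bump of height one adapted to $U$ is $O(R^{d-1})$. Hence $\lim_t\norm{w(t)}\leq C/R$ for every $R$, and the limit is zero.

Put $g=\int_t^{t+1}u$. Then $\E g=\rho$, and $\norm{g-u(t+h)}\to0$ for each $h\in[0,1]$. For fixed $s$, the difference $g-R_sg$ is given by \eqref{rep}, for some bounded drift, with
\[
w_0=-s^2(u(t+1)-u(t))\quad\text{and}\quad H=F(\cdot,g)-\int_t^{t+1}F(\cdot,u).
\]
Both tend to zero in $\norm\cdot$. So $\norm{u(t)-R_sg}\to0$ by \eqref{crude}. With \eqref{relax}, this gives $\lim_t\norm{u(t)-m(\cdot,\rho)}\leq Cs^{-c'}$ for every large $s$.
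\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:par}]
By $L^1$ contraction and \eqref{meps}, it suffices to treat $u_0$ which takes constant rational values on finitely many rational cubes and vanishes elsewhere. Let $\tilde u^\epsilon$ be the solution started from $\cM^\epsilon u_0$, and fix an integer $t_0$.

Consider a cube, or the exterior region, on which $u_0=\rho$. By the Gaussian upper bound, at time $\epsilon^2t_0$ the functions $u^\epsilon$ and $\tilde u^\epsilon$ agree there with $(T_{t_0}\rho)(\cdot/\epsilon)$ and $m(\cdot/\epsilon,\rho)$, up to $O(\epsilon)$ in $L^1$. By the ergodic theorem, almost surely,
\[
\lim_{\epsilon\to0}\norm{(u^\epsilon-\tilde u^\epsilon)(\cdot,\epsilon^2t_0)}_{L^1(\R^d)}=\int\norm{T_{t_0}\rho-m(\cdot,\rho)}\Big|_{\rho=u_0(x)}dx.
\]
By Proposition~\ref{p:relax} the right side tends to zero as $t_0\to\infty$. By $L^1$ contraction, $(u^\epsilon-\tilde u^\epsilon)(\cdot,t)\to0$ in $L^1$ for every $t>0$. Proposition~\ref{p:prep} completes the proof.
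\end{proof}

\end{document}
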